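\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{PARA}{}[section]
\newtheorem{theorem}[PARA]{Theorem}
\newtheorem{lemma}[PARA]{Lemma}
\newtheorem{proposition}[PARA]{Proposition}
\newtheorem{corollary}[PARA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[PARA]{Definition}
\newtheorem{remark}[PARA]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}

\title{Anosov energy levels, autonomous Hamiltonians,\\ and cascades of holomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the flow of an autonomous Hamiltonian on $\R^{2n}$, $n\ge3$, is never Anosov on a compact regular energy level. The same holds in every uniruled symplectic manifold of dimension at least six. The level is not assumed to be of contact type, or stable. The proof rests on a decomposition of holomorphic curves in a long neck into cascades, which yields the length bound that usually comes from stability.
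\end{abstract}

\tableofcontents

\section{Introduction}

To study a hypersurface $\Sigma$ of a symplectic manifold by stretching the neck, one normally assumes that $\Sigma$ is of contact type, or at least stable~\cite{BEHWZ}. This bounds the length of the loops along which holomorphic curves cross the neck. An energy level of an autonomous Hamiltonian need not be stable, even if its flow is Anosov~\cite{CFP}. In this paper we show that the Anosov property by itself gives such a bound, and we deduce that \emph{there are no compact Anosov energy levels in $\R^{2n}$ for $n\ge3$}.

The question of whether such levels exist is attributed to Herman~\cite{He}. A theorem of Viterbo and Eliashberg~\cite[\S1.7]{EGH} excludes negatively curved Lagrangian submanifolds from uniruled manifolds of dimension at least six, and thereby rules out the most obvious construction. Its proof is an index computation which adapts to stable Anosov hypersurfaces, and we claim no novelty in that case. Macarini and Paternain~\cite{MP} found obstructions to Anosov Reeb flows by means of equivariant symplectic homology. Recently Beiner~\cite{Be} obtained obstructions to Anosov flows from embedded contact homology and holomorphic curves. As far as we know, the question for levels which are not stable has so far been addressed only in $\R^4$.

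Our decomposition resembles the one in the Morse-Bott analysis of Bourgeois and Oancea~\cite{BO}. The transversally nondegenerate orbits of an autonomous Hamiltonian come in families. They show that, under a perturbation of size $\delta\to0$, a Floer cylinder turns into a cascade: finitely many nontrivial pieces, joined by cylinders of length of order $1/\delta$ which drift along these families. In our setting the energy plays the role of the drifting parameter. Like them, we use exponential weights for the limit curves.

Several ideas are borrowed. Slow stretching along hypersurfaces which are not stable is due to Fish and Hofer~\cite{FH}. Lemmas~\ref{lem:growth} and~\ref{lem:annulus} are relatives of their area and curvature estimates, and of those of Cristofaro-Gardiner and Prasad~\cite{CP}; we give direct proofs. Averaging over the energy goes back to Struwe~\cite{St}. Shadowing was applied to Floer cylinders of small energy by \c Cineli, Ginzburg and G\"urel~\cite{CGG}. The new ingredient is the uniform length bound of Proposition~\ref{prop:cascade}.

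\medskip

The paper is organized as follows. Section~\ref{sec:setup} collects two facts on Anosov flows and defines the necks. Section~\ref{sec:main} states the transversality, decomposition and compactness results and derives the main theorem from them. They are proved in Section~\ref{sec:proofs}, except for the exponential convergence at the ends, which is the subject of the Appendix.

\medskip

Here is an outline of the argument. We stretch a thin band of energy levels around $\Sigma$ into a neck $[-L,L]\times\Sigma$, and we consider a holomorphic curve of bounded area and genus through a fixed point in the middle. The area bound says that the slices of the curve have bounded length \emph{on average}. This gives no information near the middle, where the limit $L\to\infty$ is taken.

We show that, outside a bounded number of blocks of bounded height, the curve consists of cylinders whose slices are pseudo-orbits. Each such cylinder is shadowed by one and the same orbit, however long it is. Hence the length of its slices varies by a factor of at most two, and the bound can be carried all the way to the middle. The limit is then a punctured curve asymptotic to closed orbits. Since the stable bundle is Lagrangian, such curves have too small an index to pass through a generic point.

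\medskip

\noindent{\bf Theorem.} {\it Let $n\ge3$.
\begin{enumerate}
\item[(i)] No closed hypersurface in $\R^{2n}$ has an Anosov characteristic flow.
\item[(ii)] If a closed symplectic manifold of dimension $2n$ contains a closed hypersurface with Anosov characteristic flow, then its Gromov--Witten invariants with a point constraint vanish in every genus and in every nonzero homology class. In particular it is not uniruled.
\end{enumerate}}

Both assertions follow from the local statement in Theorem~\ref{thm:main}. The bound on $n$ is optimal (Remark~\ref{rmk:four}), so that $\R^{2n}$, $n\ge 2$, contains a compact Anosov energy level if and only if $n=2$.

\section{Anosov levels and their necks}\label{sec:setup}

All manifolds and forms are smooth. Let $(M,\Omega)$ be a symplectic manifold of dimension $2n$, let $\Sigma\subset M$ be a closed connected hypersurface, and put $\omega:=\Omega|_\Sigma$. We call $\Sigma$ an {\bf Anosov level} if $\ker\omega$ is spanned by a vector field $X$ whose flow $\phi^t$ is Anosov. We fix such an $X$, a $1$-form $\lambda$ with $\lambda(X)=1$, and a metric on $\Sigma$. We put $\xi:=\ker\lambda$. Nothing is assumed about $d\lambda$.

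An {\bf $\eta$-pseudo-orbit} of period $T$ is a $C^1$ loop $y:\R/T\Z\to\Sigma$ such that $|\dot y-X(y)|\le\eta$.

\begin{lemma}\label{lem:shadow}
There exists $\eta_0>0$ such that, in any continuous one-parameter family of $\eta_0$-pseudo-orbits, any two periods satisfy $T\le2T'$.
\end{lemma}

\begin{proof}
Let $\kappa>0$ be smaller than a quarter of the shortest period of $X$. We use two classical properties of Anosov flows.

By expansivity~\cite{BW} there is $\delta\in\,]0,1/3]$ with the following property. If $z$ and $\bar z$ are orbits, reparametrized by increasing homeomorphisms of $\R$, and $\mathrm{dist}(z(x),\bar z(x))<3\delta$ for all $x$, then $\bar z(x)=\phi^{\tau(x)}z(x)$ with $|\tau(x)|<\kappa$. By the choice of $\kappa$ the function $\tau$ is unique and continuous.

By shadowing~\cite[Theorem~18.1.6]{KH} there is $\eta_0>0$ such that, for every $\eta_0$-pseudo-orbit $y$, one can find $q\in\Sigma$ and $\beta:\R\to\R$ with $3/4\le\beta'\le3/2$ and $\mathrm{dist}(y(t),\phi^{\beta(t)}q)<\delta$ for all $t\in\R$. We set
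$$
\nu(y):=\limsup_{x\to\infty}\beta(Tx)/x\ \in\ [3T/4,\,3T/2].
$$

Let $\bar y$ be a second $\eta_0$-pseudo-orbit, with data $\bar T,\bar q,\bar\beta$, such that $\mathrm{dist}(y(Tx),\bar y(\bar Tx))<\delta$ for all $x$. Expansivity applies to $z(x)=\phi^{\beta(Tx)}q$ and $\bar z(x)=\phi^{\bar\beta(\bar Tx)}\bar q$. The continuous function $\bar\beta(\bar Tx)-\beta(Tx)-\tau(x)$ takes values in the discrete set $\{t:\phi^t\bar q=q\}$, so it is constant. Hence $\nu(\bar y)=\nu(y)$. Thus $\nu$ is independent of the choices and locally constant. Along a family we get $T\le4\nu/3\le2T'$.
\end{proof}

Let $N$ be any neighbourhood of $\Sigma$. By the coisotropic neighbourhood theorem, $N$ contains a collar $[-3\eps,3\eps]\times\Sigma$ on which
$$
\Omega=\omega+d(r\lambda)=dr\wedge\lambda+\omega_r,\qquad \omega_r:=\omega+r\,d\lambda .
$$
Let $X_r$ be defined by $\iota_{X_r}\omega_r=0$ and $\lambda(X_r)=1$. Up to sign, this is the vector field of the autonomous Hamiltonian $r$. We take $\eps$ so small that, for $|r|\le3\eps$, the field $X_r$ is Anosov and $|X_r-X|\le\eta_0/2$. We write $\pi:T\Sigma\to\xi$ for the projection along $X_r$, and we choose a smooth family $J_r$ of $\omega_r$-compatible complex structures on $\xi$.

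Let $E^s_r$ and $E^u_r$ be the stable and unstable bundles of $X_r$, which depend continuously on $r$. We put $\Lambda_r:=\pi(E_r^s)$.

\begin{lemma}\label{lem:maslov}
The subbundle $\Lambda_r\subset(\xi,\omega_r)$ is Lagrangian. For every closed orbit $\gamma$ of $X_r$, possibly iterated, and every symplectic trivialization of $\gamma^*\xi$, the Conley-Zehnder index of $\gamma$ equals the Maslov index of the loop $\gamma^*\Lambda_r$.
\end{lemma}

\begin{proof}
The flow preserves $\omega_r$, contracts $E^s_r$ in the future and contracts $E^u_r$ in the past. Hence both bundles are isotropic. Their projections are complementary in $\xi$, so they are Lagrangian.

Since $\gamma$ is hyperbolic, its Conley-Zehnder index equals its mean index. Thus both indices in the statement double when $\gamma$ is iterated twice. They also change in the same way under a change of trivialization. We may therefore assume that $\gamma^*\Lambda_r$ is orientable, and use a trivialization in which the Lagrangian splitting is constant. The Maslov index is then zero. The linearized flow has the form $\mathrm{diag}(P_t,{}^tP_t^{-1})$. Its unitary part is a real orthogonal matrix, so the mean index is zero as well.
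\end{proof}

We now define the necks. We fix smooth odd functions $\varphi,\psi:\R\to\R$ such that
\begin{itemize}
\item $\varphi'\ge0$ everywhere, $\varphi'>0$ on $[-2,2]$, and $\varphi=\eps$ on $[3,\infty[$;
\item $\psi=0$ on $[-2,2]$, $0<\psi'\le1$ on $]2,\infty[$, and $\psi'=1$ on $[3,\infty[$.
\end{itemize}
For $4\le L<\infty$ we put $\varphi_L:=\varphi+\eps\psi/L$. We identify the {\bf neck} $Z_L:=[-L,L]\times\Sigma$ with a subset of $N$ via $(a,y)\mapsto(\varphi_L(a),y)$. Then
\begin{equation}\label{eq:Omega}
\Omega=\varphi_L'(a)\,da\wedge\lambda+\omega_{\varphi_L(a)},\qquad \varphi_L'(a)=\eps/L\ \text{ for }|a|\ge3 .
\end{equation}
We also put $Z_\infty:=\R\times\Sigma$ and $\varphi_\infty:=\varphi$. For $L\le\infty$ we define an almost complex structure and a Hermitian metric on $Z_L$ by
$$
J^0_L\p_a=X_r,\qquad J^0_L|_\xi=J_r,\qquad da^2+\lambda^2+\omega_r(\pi\cdot,J_r\pi\cdot),\qquad r=\varphi_L(a).
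$$
They are bounded with all derivatives uniformly in $L$, and they converge in $C^\infty_{loc}$ as $L\to\infty$. For finite $L$ the structure $J_L^0$ is compatible with $\Omega$. None of the data depend on $L$ in the region $|a|\le2$.

Let $B$ be an open ball whose closure lies in $]-1,1[\,\times\Sigma$. We denote by $\cJ$ the space of $\Omega$-compatible almost complex structures on $[-1,1]\times\Sigma$ which coincide with $J^0_L$ outside $B$. For $J\in\cJ$ we let $J_L$ be equal to $J$ on $B$ and to $J^0_L$ on $Z_L\setminus B$, and we adjust the metric in $B$ so that it is Hermitian. For finite $L$ we extend $J_L$ arbitrarily to a compatible structure on $M$.

Let $u=(a,y)$ be a $J_L$-holomorphic curve in the region $|a|\ge1$ of $Z_L$. In a holomorphic coordinate $s+it$ the equation reads
$$
\alpha:=y^*\lambda=a_s\,dt-a_t\,ds,\qquad \pi y_t=J_r\pi y_s .
$$
We put $p:=|\pi y_s|$ and we call $\sigma:=p^2\,ds\wedge dt$ the {\bf transverse energy}. The area form of $u$ is $da\wedge\alpha+\sigma$, where $da\wedge\alpha=|\nabla a|^2ds\wedge dt$. For finite $L$ we have
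\begin{equation}\label{eq:energy}
u^*\Omega=\varphi_L'(a)\,da\wedge\alpha+\sigma .
\end{equation}
Moreover $\Delta a\,ds\wedge dt=d\alpha=y^*d\lambda$. Since $d\lambda(X_r,X_r)=0$, there is a constant $K$, independent of $u$ and $L$, such that
\begin{equation}\label{eq:laplace}
|\Delta a|\le K(|\nabla a|\,p+p^2).
\end{equation}

Let $c$ be a regular value of $a$. The {\bf slices} $a^{-1}(c)$ will always be compact. We parametrize their circles so that $\lambda(\dot y)=1$, and then
\begin{equation}\label{eq:slice}
\dot y=X_r(y)+\pi\dot y,\qquad |\pi\dot y|=p/|\nabla a| .
\end{equation}
We define the {\bf length} and the {\bf defect} of the slice by
$$
\ell(c):=\int_{a^{-1}(c)}\alpha,\qquad e(c):=\int_{a^{-1}(c)}|\pi\dot y|^2\,\alpha .
$$
Over any interval of values of $a$, the coarea formula gives
\begin{equation}\label{eq:coarea}
\int\ell(c)\,dc=\int da\wedge\alpha,\qquad \int e(c)\,dc\le\int\sigma .
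\end{equation}

\section{The cascade decomposition}\label{sec:main}

Given $J\in\cJ$, $g\ge0$, $E>0$ and a finite $L$, we denote by $\cM_L(g,E;J)$ the set of nonconstant $J_L$-holomorphic maps $u:S\to M$ such that $S$ is a compact connected Riemann surface of genus at most $g$, and
$$
u(\p S)\cap N=\emptyset,\qquad \int_Su^*\Omega\le E .
$$
The boundary $\p S$ may be empty. The functions $a$ and $y$ are defined on $u^{-1}(Z_L)$.

\begin{definition}
A {\bf punctured curve} is a nonconstant $J_\infty$-holomorphic map $v:\dot S\to Z_\infty$, where $\dot S$ is a closed connected Riemann surface with finitely many points removed, subject to the following condition. Near each puncture there are holomorphic coordinates $(s,t)\in\R^\pm\times\R/T\Z$ in which $v$ converges exponentially in $C^1$, as $s\to\pm\infty$, to $(s+s_0,\gamma(t+t_0))$. Here $\gamma$ is a $T$-periodic orbit of $X_{\pm\eps}$. The curve is {\bf simple} if it is injective outside a discrete set.
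\end{definition}

\begin{proposition}\label{prop:generic}
Let $n\ge3$. There exist $J\in\cJ$ and $x\in B$ such that no simple punctured curve passes through $x$.
\end{proposition}

\begin{proposition}[Cascade decomposition]\label{prop:cascade}
Given $J$, $g$ and $E$, there exist $C$ and $L_0$ such that the following hold for all $L\ge L_0$ and $u\in\cM_L(g,E;J)$.
\begin{enumerate}
\item[(i)] Outside a union of at most $C$ unit intervals, every $c$ with $2\le|c|\le L/2$ is a regular value of $a$, and the circles of $a^{-1}(c)$ are $\eta_0$-pseudo-orbits.
\item[(ii)] We have $\ell(c)\le C$ for every regular value $c$ with $2\le|c|\le L/2$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:limit}
Let $L_k\to\infty$ and let $u_k\in\cM_{L_k}(g,E;J)$ be curves through a point $x\in B$. Then there is a simple punctured curve through $x$.
\end{proposition}

These three statements are proved in Section~\ref{sec:proofs}. Together they give our main result.

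\begin{theorem}\label{thm:main}
Let $\Sigma$ be an Anosov level in a symplectic manifold $(M,\Omega)$ of dimension $2n\ge6$, and let $N$ be a neighbourhood of $\Sigma$. There is a point $x\in N$ with the following property. For all $g$ and $E$ there is a compatible almost complex structure on $M$ for which no nonconstant compact connected holomorphic curve, with genus at most $g$, area at most $E$ and boundary outside $N$, passes through $x$.
\end{theorem}

\begin{proof}
Take $J$ and $x$ as in Proposition~\ref{prop:generic}. The image of $x$ in $M$ does not depend on $L$. By Proposition~\ref{prop:limit} the structure $J_L$ has the required property for all large $L$.
\end{proof}

\begin{proof}[\bf Proof of the Theorem in the Introduction]
(i) We may assume that the hypersurface is connected. It lies in a ball, and hence in $\C P^n$ with a suitable multiple of the Fubini--Study form. By Gromov's theorem~\cite{Gr}, for every compatible almost complex structure each point of $\C P^n$ lies on a holomorphic sphere in the class of a line. By Theorem~\ref{thm:main} the hypersurface is not Anosov.

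(ii) Suppose that an invariant of genus $g$ in a class $A\ne0$, with a point constraint, is nonzero. Then for every compatible structure there is a stable curve of genus $g$ and class $A$ through $x$. One of its nonconstant components passes through $x$, and has genus at most $g$ and area at most $\Omega(A)$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

Bessa, Rocha and Torres~\cite{BRT} proved that a compact connected regular energy level is Anosov if all closed orbits are hyperbolic on the nearby levels of all $C^2$-close Hamiltonians. We obtain the following consequence.

\begin{corollary}
Let $\Sigma$ be a compact component of a regular level of $H:\R^{2n}\to\R$, $n\ge3$. There are arbitrarily $C^2$-small perturbations of $H$ for which the continuation of $\Sigma$ carries a closed orbit which is not hyperbolic. \hfill$\square$
\end{corollary}

\begin{remark}\label{rmk:four}
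The theorem fails for $n=2$; this observation is presumably known. Givental~\cite{Gi} constructed Lagrangian embeddings in $\R^4$ of the closed nonorientable surfaces of Euler characteristic $-4k$, $k\ge1$. For a hyperbolic metric on such a surface, a small cosphere bundle inside a Weinstein neighbourhood is an Anosov level in $\R^4$. The hypothesis $n\ge3$ enters our proof only through the dimension formula~\eqref{eq:dim}.
\end{remark}

\section{Holomorphic curves in the neck}\label{sec:proofs}

We prove Proposition~\ref{prop:generic} in~\S\ref{sec:transv}. The estimates of~\S\ref{sec:slices} are used in~\S\ref{sec:cascades} to prove Proposition~\ref{prop:cascade}, and again in~\S\ref{sec:compact} to prove Proposition~\ref{prop:limit}.

\subsection{Transversality}\label{sec:transv}

Let $\gamma$ be a $T$-periodic orbit of $X_{\pm\eps}$. A unitary trivialization of $\gamma^*\xi$ gives coordinates $(a,\theta,z)\in\R\times\R/T\Z\times\C^{n-1}$ near $\R\times\gamma$. If $\gamma$ is iterated, they are coordinates on a finite cover. In them $J_\infty$ depends only on $(\theta,z)$ and equals $i$ along $\{z=0\}$. The linearized flow is symplectic, so the $z$-component of $X_{\pm\eps}$ is $iS_\infty(\theta)z+O(|z|^2)$ with $S_\infty$ symmetric. The self-adjoint operator
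$$
A_\infty:=i\p_\theta+S_\infty
$$
has trivial kernel, because $\gamma$ is hyperbolic.

\begin{proof}[\bf Proof of Proposition~\ref{prop:generic}]
We use the usual Fredholm setup for punctured curves~\cite[Lectures~6 and~7]{We}. Once exponential convergence is given, stability plays a role in that setup only through the form of the linearized operator on the ends. We check this point.

Fix the topological type and the asymptotic orbits. We consider maps which differ on each end from a cylinder $(s+s_0,\gamma(t+t_0))$ by an element of a Sobolev space with a small exponential weight. As in~\cite{BO}, the constants $s_0$ and $t_0$ are kept as additional parameters. These cylinders are holomorphic, so $\bar\p_{J_\infty}$ is a smooth section of the corresponding weighted bundle. On an end its linearization is asymptotic to
$$
\p_s+\begin{pmatrix} i\p_t & b(t)\\ 0 & A_\infty\end{pmatrix}
$$
in the splitting $\C\oplus\C^{n-1}$. The lower left entry vanishes because $J_\infty=i$ along $\{z=0\}$. The term $b$ has order zero, and it is absent in the stable case.

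The spectrum of this triangular matrix of operators is the union of the spectra of its diagonal entries. It is therefore real, discrete, and independent of $b$. By~\cite{LM} the linearization is Fredholm for small positive weights, and it remains so when $b$ is scaled to zero. Hence the expected dimension of the moduli space at a curve $v$ is given by the usual formula
$$
(n-3)\chi(\dot S)+2c_1(v^*\xi)+\sum_{+}\mu_{CZ}(\gamma)-\sum_{-}\mu_{CZ}(\gamma).
$$
The sums run over the positive and negative punctures, and $c_1$ is taken relative to the chosen trivializations.

The Lagrangian subbundle $\Lambda_{\varphi(a)}$ defines a nowhere vanishing section of $(\det_\C\xi)^{\otimes2}$ over all of $Z_\infty$. By Lemma~\ref{lem:maslov} its winding number along $\gamma$ is $\mu_{CZ}(\gamma)$. The last three terms therefore add up to zero. Curves with one marked point thus have expected dimension
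\begin{equation}\label{eq:dim}
(n-3)\chi(\dot S)+2\ \le\ 2n-4 .
\end{equation}

A simple curve which meets $B$ has an injective point in $B$, where $J$ can be varied freely. By the standard Sard--Smale argument, all such curves are regular for $J$ in a set of second category in $\cJ$. For such a $J$, the simple marked curves which meet $B$ form countably many manifolds of dimension at most $2n-4$. Their images under evaluation have measure zero, and we choose $x\in B$ outside these images.
\end{proof}

\subsection{Slices and annuli}\label{sec:slices}

In this subsection $u=(a,y):P\to[c_0,c_1]\times\Sigma$ is a compact $J_L$-holomorphic curve, $L\le\infty$. We assume that $[c_0,c_1]$ is disjoint from $]-1,1[$, that $c_0$ and $c_1$ are regular values of $a$, and that $\p P=a^{-1}(\{c_0,c_1\})$. We write $\sigma(P):=\int_P\sigma$. No constant depends on $u$ or $L$.

\begin{lemma}\label{lem:growth}
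For all regular values $c,c'\in[c_0,c_1]$ we have
$$
\ell(c)\le2\ell(c')+\big(K^2(c_1-c_0)+2K\big)\sigma(P).
$$
\end{lemma}

\begin{proof}
By Stokes' theorem $|\ell(c)-\ell(c')|\le\int_P|d\alpha|$. In particular the supremum $\ell^*$ of $\ell$ is finite. By~\eqref{eq:laplace}, \eqref{eq:coarea} and the Cauchy--Schwarz inequality,
$$
\ell^*\le\ell(c')+K\sqrt{(c_1-c_0)\,\ell^*\sigma(P)}+K\sigma(P).
$$
The middle term is at most $\frac12\ell^*+\frac12K^2(c_1-c_0)\sigma(P)$.
\end{proof}

\begin{lemma}\label{lem:short}
There exists $\rho>0$ such that, if $e(c)\le\rho$, then $\int\alpha\ge\rho$ on each circle of the slice $a^{-1}(c)$.
\end{lemma}

\begin{proof}
Suppose that $T:=\int\alpha<\rho$ on some circle. By~\eqref{eq:slice} the loop $y$ has Riemannian length at most $C(T+\sqrt{T\rho})\le2C\sqrt{T\rho}$. For small $\rho$ it bounds a disc in $\Sigma$ of area at most $C'T\rho$. Stokes' theorem gives $0<T=\int y^*\lambda\le C''T\rho$, which is impossible if $\rho<1/C''$.
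\end{proof}

The next lemma requires no upper bound on the length of the slices.

\begin{lemma}\label{lem:annulus}
For every $\eta>0$ there exists $\hbar>0$ with the following property. Assume that $P$ is an annulus with one boundary circle on each of the levels $c_0$, $c_1$, and that
$$
3\le c_1-c_0\le5,\qquad \ell(c_0)\ge\rho,\qquad\sigma(P)\le5\hbar .
$$
Then $\nabla a\ne0$ and $p\le\eta|\nabla a|$ on $a^{-1}([c_0+1,c_1-1])$.
\end{lemma}

\begin{proof}
We identify $P$ holomorphically with $[c_0,c_1]\times\R/T\Z$, for a suitable $T$, in such a way that $a=s$ on the boundary. The function $f:=a-s$ vanishes on $\p P$. It satisfies $|f|\le5$ and, by the Poincar\'e inequality in the variable $s$, also $\|f\|\le5\|\nabla f\|$. Norms are taken in $L^2(P)$. Using~\eqref{eq:laplace} and $|\nabla a|\le1+|\nabla f|$ we get
$$
\|\nabla f\|^2=-\int f\,\Delta a\le K\int|f|\big((1+|\nabla f|)p+p^2\big)\le10K\|\nabla f\|\,\|p\|+5K\|p\|^2 .
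$$
Since $\|p\|^2=\sigma(P)$, this gives
\begin{equation}\label{eq:L2}
\|f\|^2+\|\nabla f\|^2+\|p\|^2\le C\hbar ,
\end{equation}
with $C$ independent of $T$.

For small $\hbar$, Lemma~\ref{lem:growth} gives $\ell\ge\rho/3$ at all regular values. Since
$$
\int\ell(c)\,dc=\|\nabla a\|^2=(c_1-c_0)T+\|\nabla f\|^2,
$$
we get $T\ge\rho/4$.

By~\eqref{eq:L2} the area of $u$ on a disc of radius $r_0\le\rho/8$ in $P$ is at most $2\pi r_0^2+2C\hbar$. We fix $r_0$, and then $\hbar$, so small that the mean value inequality for holomorphic curves~\cite[Lemma~4.3.1]{MS} applies on these discs. Together with elliptic bootstrapping, it gives uniform bounds for the derivatives of $u$ of each order, on a neighbourhood of fixed size of
$$
P_0:=\{c_0+\tfrac12\le s\le c_1-\tfrac12\}.
$$
By interpolation with~\eqref{eq:L2}, the functions $f$, $\nabla f$ and $p$ tend to zero uniformly on $P_0$ as $\hbar\to0$. This proves the conclusion at the points of $P_0$.

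It remains to show that $a^{-1}([c_0+1,c_1-1])\subset P_0$. Suppose for instance that $s(\zeta)<c_0+\frac12$ and $c_0+1\le a(\zeta)\le c_1-1$. Let $U$ be the component containing $\zeta$ of the preimage of the ball of radius $\frac14$ around $u(\zeta)$. We have $a\ge c_0+\frac34$ on $U$, whereas $a<c_0+\frac34$ on the circles $s=c_0$ and $s=c_0+\frac12$. Hence $U$ lies between these circles, and $f\ge\frac14$ on $U$. The area of $u|_U$ is then at most
$$
\int_U\big(2+2|\nabla f|^2+p^2\big)\le32\|f\|^2+2\|\nabla f\|^2+\|p\|^2\le32C\hbar .
$$
For small $\hbar$ this contradicts the monotonicity lemma. The other boundary collar is treated in the same way.
\end{proof}

From now on we fix $\hbar\le\rho$ so small that, under the hypotheses of Lemma~\ref{lem:annulus}, the circles of the slices over $[c_0+1,c_1-1]$ are $\eta_0$-pseudo-orbits. This is possible by~\eqref{eq:slice}, because $|X_r-X|\le\eta_0/2$.

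\subsection{Cascades}\label{sec:cascades}

\begin{proof}[\bf Proof of Proposition~\ref{prop:cascade}]
We call a quantity bounded if it has a bound which depends on $J$, $g$ and $E$, but not on $u$ or $L$. By~\eqref{eq:Omega}, \eqref{eq:energy} and~\eqref{eq:coarea},
\begin{equation}\label{eq:total}
\int_{1\le|a|\le L}\sigma\le E,\qquad \int_{3\le|c|\le L}\ell(c)\,dc\le\frac{EL}{\eps}.
\end{equation}

\medskip\noindent\emph{Step 1: cutting levels.}
Consider the integers $j$ such that $[j,j+1]\subset\{2\le|c|\le L\}$. We call $j$ {\bf quiet} if the transverse energy over $[j,j+1]$ is less than $\hbar$. At most $E/\hbar$ of these integers are not quiet. For each quiet $j$ we use~\eqref{eq:coarea} to choose a regular value $c_j\in\,]j,j+1[$ with $e(c_j)<\hbar$. By Lemma~\ref{lem:short} each circle of $a^{-1}(c_j)$ has length at least $\rho$.

For large $L$ there are at least $L/4$ quiet integers in $[L/2,L-2]$. By~\eqref{eq:total} one of them, say $j_+$, satisfies $\int_{j_+}^{j_++1}\ell\le4E/\eps$. Integrating the inequality of Lemma~\ref{lem:growth} over $c'$ we obtain
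$$
\ell(c_{j_+})\le C_1:=8E/\eps+(K^2+2K)E .
$$
In the same way we find a cutting level $c_{j_-}\in[-L+1,-L/2]$ with $\ell(c_{j_-})\le C_1$. The compact surface $S':=a^{-1}([c_{j_-},c_{j_+}])$ has genus at most $g$ and at most $2C_1/\rho$ boundary circles. Hence
\begin{equation}\label{eq:chi}
\chi(S')\ge-2g-2C_1/\rho .
\end{equation}

\medskip\noindent\emph{Step 2: counting the pieces.}
We cut $S'$ along all the slices $a^{-1}(c_j)$ and call the resulting connected surfaces {\bf pieces}. A piece is {\bf straight} if it is an annulus which does not meet $\{|a|\le3/2\}$ and whose two boundary circles lie on different levels. We claim that the number of pieces which are not straight is bounded. If $S$ itself is a piece this is clear, so we assume that each piece has nonempty boundary.

We call a piece {\bf heavy} if it is of one of the following two types.
\begin{enumerate}
\item[(a)] It meets $\{|a|\le3/2\}$. Its boundary lies outside the region $\{|a|\le2\}$, in which $\Omega$ and $J_L$ do not depend on $L$. By monotonicity its $\Omega$-area has a fixed positive lower bound.
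\item[(b)] It does not meet $\{|a|\le3/2\}$, and its whole boundary lies on one level. It is then contained in a slab of height at most $h:=E/\hbar+3$, with $\ell\ge\rho$ at one end and $\ell=0$ at the other. By Lemma~\ref{lem:growth} its transverse energy is at least $\rho/(K^2h+2K)$.
\end{enumerate}
Thus the number of heavy pieces is bounded. Each of them has Euler characteristic at most $1$. Any other piece has at least two boundary circles, so it is either straight or has negative Euler characteristic. The Euler characteristics of all the pieces add up to $\chi(S')$, and the claim follows from~\eqref{eq:chi}.

\medskip\noindent\emph{Step 3: proof of (i).}
We call an integer $j\in[j_-+2,j_+-2]$ {\bf tame} if $j-2,\dots,j+2$ are quiet and all the pieces between $c_{j-2}$ and $c_{j+2}$ are straight. By Steps~1 and~2, the number of integers in $[j_-,j_+]$ which are not tame is bounded.

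If $j$ is tame, each component of $a^{-1}([c_{j-2},c_{j+2}])$ is an annulus satisfying the hypotheses of Lemma~\ref{lem:annulus}. Moreover $[j,j+1]\subset[c_{j-2}+1,c_{j+2}-1]$. Hence every $c\in[j,j+1]$ is a regular value, and its slice consists of $\eta_0$-pseudo-orbits.

\medskip\noindent\emph{Step 4: proof of (ii).}
We divide $[2,j_++1]$ into maximal runs of intervals $[j,j+1]$ with $j$ tame, and the complementary blocks. There is a bounded number of runs and blocks, and the blocks have bounded height.

Over a run, $a$ is a proper submersion. The curve is therefore a union of cylinders, each of which is swept out by a continuous family of $\eta_0$-pseudo-orbits. The function $\ell$ is the sum of their periods. By Lemma~\ref{lem:shadow} we have $\ell(c)\le2\ell(c')$ for all $c,c'$ in the run, whatever its height.

Over a slightly enlarged block, Lemma~\ref{lem:growth} gives $\ell(c)\le2\ell(c')+C_2$ with $C_2$ bounded.

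Starting from $\ell(c_{j_+})\le C_1$, we reach any regular value in $[2,L/2]$ by a bounded number of applications of these two inequalities. The negative half of the neck is treated in the same way.
\end{proof}

\subsection{Compactness}\label{sec:compact}

We use the target-local compactness theorem of Fish~\cite{Fi}, in the exhaustive form of~\cite{FH2}. Suppose that almost Hermitian structures converge in $C^\infty_{loc}$ on an exhaustion of a manifold. Consider proper holomorphic curves in the members of the exhaustion, without constant components, with bounded genus and with bounded area over each compact set. Then a subsequence converges to a proper nodal curve without boundary. The convergence is smooth, after reparametrization, on compact sets away from the nodes, and the images converge locally in the Hausdorff sense.

\begin{proof}[\bf Proof of Proposition~\ref{prop:limit}]
By Proposition~\ref{prop:cascade} and~\eqref{eq:coarea}, the area of $u_k$ over a unit interval in $\{2\le|c|\le L_k/2\}$ is at most $C+E$. Over $[-2,2]$ the area is bounded by a multiple of $E$. The compactness theorem therefore applies, and the limit has a nonconstant irreducible component through $x$. This is a proper $J_\infty$-holomorphic curve of genus at most $g$.

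It factors through a finite branched cover of the normalization of its image. Indeed, the construction in~\cite[Proposition~2.5.1]{MS} is local in the target and applies to proper maps. We obtain a proper connected curve $v:\dot S\to Z_\infty$ through $x$ which is injective outside a discrete set. A finite branched cover multiplies the cup product on $H^1_c$ by its degree, so $\dot S$ also has genus at most $g$.

By Fatou's lemma the transverse energy of $v$ is at most $E$, and $\int_j^{j+1}\ell\le C$ for $|j|\ge3$. By Lemma~\ref{lem:growth} the function $\ell$ is bounded on $\{|c|\ge3\}$.

We now apply the construction of \S\ref{sec:cascades} to $v$. All $j$ with $|j|$ large are quiet, and there are finitely many heavy pieces. The compact surfaces $a^{-1}([c_{-j},c_j])$ have bounded genus and a bounded number of boundary circles, so their Euler characteristics are bounded from below. As in Step~2, all but finitely many pieces are straight.

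Thus $\dot S$ is the union of a compact surface and of finitely many ends, each of which is an infinite chain of straight pieces. By Proposition~\ref{prop:asymptotic} the map $v$ is a punctured curve.
\end{proof}

\appendix
\section{Appendix: Asymptotic estimates}

The following statement is well known for stable hypersurfaces. We give a proof which does not use stability. As in the appendix of~\cite{BO}, the directions transverse to the orbit are estimated first.

\begin{proposition}\label{prop:asymptotic}
Let $v$ be a $J_\infty$-holomorphic half-infinite annulus which is a chain of straight pieces between the cutting levels $c_j$, $j\ge j_0$. Assume that its transverse energy is finite and that $\ell$ is bounded. Then there is a closed orbit $\gamma$ of $X_\eps$ such that, in suitable holomorphic coordinates, $v$ converges exponentially in $C^1$ to $(s,\gamma(t))$. The same holds at a negative end, with $X_{-\eps}$.
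\end{proposition}

\begin{proof}
The transverse energy over $[c_{j-2},c_{j+2}]$ tends to zero. By Lemma~\ref{lem:annulus} all large $c$ are regular values, and the slices are loops $y_c$ such that $\dot y_c-X_\eps(y_c)\to0$ uniformly. Their periods are bounded, and they are bounded away from zero by Lemma~\ref{lem:growth}.

By the Arzel\`a--Ascoli theorem, each sequence $y_{c}$ with $c\to\infty$ has a subsequence which converges in $C^1$ to a closed orbit of $X_\eps$. An Anosov flow has only finitely many closed orbits of bounded period. Since the family $y_c$ is continuous, it converges up to shifts to a single $T$-periodic orbit $\gamma$.

In the coordinates of \S\ref{sec:transv}, the end is therefore the graph of a function $z(a,\theta)$ which tends to zero in $C^1$. All the derivatives of $z$ are bounded, by the bounds in the proof of Lemma~\ref{lem:annulus}. The vector $J_\infty(\p_a,z_a)$ is tangent to the graph. Its $(a,\theta)$-component is $\p_\theta+O(|z|)$, and its $z$-component is
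$$
iS_\infty z+iz_a+O(|z|^2+|z||z_a|).
$$
Hence
$$
z_a+A_\infty z=Rz,
$$
where the matrix $R=O(|z|+|dz|)$ tends to zero and has bounded derivatives.

Let $m>0$ be the distance from $0$ to the spectrum of $A_\infty$, and let $Q_\pm$ be its positive and negative spectral projections. With norms in $L^2(\R/T\Z)$ we put
$$
F(a):=\|Q_+z(a)\|^2-\|Q_-z(a)\|^2 .
$$
For large $a$ we have $|R|\le m/2$, so that
$$
F'=-2\langle|A_\infty|z,z\rangle+2\langle(Q_+-Q_-)z,Rz\rangle\le-m\|z\|^2\le-mF .
$$
The function $F$ is nonincreasing and tends to zero, hence $0\le F(a)\le Ce^{-ma}$. It follows that $\int_a^\infty\|z\|^2\le F(a)/m$ decays exponentially. By elliptic estimates, so do $z$ and all its derivatives.

In the coordinates $(a,\theta)$ the complex structure of the graph is $i+O(|z|)$, and the error decays exponentially with its derivatives. In the coordinate $w=e^{-2\pi(a+i\theta)/T}$ this structure therefore extends H\"older continuously over $w=0$, where it equals $i$. The Korn--Lichtenstein theorem provides $\kappa>0$ and a holomorphic coordinate $\tilde w$ such that
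$$
\tilde w=w+O(|w|^{1+\kappa}),\qquad d\tilde w=dw+O(|w|^\kappa).
$$
We put $s+it:=-\frac T{2\pi}\log\tilde w$. Then $a-s$, $\theta-t$ and $z$ decay exponentially in $C^1$. The proof at a negative end is the same.
\end{proof}

\end{document}
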